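\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmm}{Theorem}
\newtheorem*{corr}{Corollary}
\newtheorem*{permanence}{Permanence Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\asdim}{asdim}

\title[Decomposition complexity and CAT(0) actions]
{Decomposition complexity of groups\\ acting on CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a permanence theorem for groups acting on non-positively
curved spaces which need not be locally compact. Suppose a countable
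group acts on a CAT(0) polyhedral complex with finitely many shapes,
or acts cocompactly with discrete orbits on a complete CAT(0) space.
Then the group is exact, or coarsely embeddable in Hilbert space, if
and only if its point stabilizers are. It has finite decomposition
complexity (FDC) if the stabilizers and the space do, and there is a
corresponding bound on its asymptotic dimension. We verify the
hypothesis on the space when it is Gromov hyperbolic; for cube
complexes and buildings it is known. In particular, all countable
subgroups of Kac--Moody groups have FDC.
\end{abstract}

\maketitle

\section{Introduction}

We study how finite decomposition complexity (FDC) passes to a group
from the stabilizers of an action. This property was introduced by
Guentner, Tessera and Yu \cite{GTY}. They showed that it implies the
stable Borel conjecture, and that a group acting on a tree inherits it
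from the vertex stabilizers. Our purpose is to replace the tree by a
CAT(0) space of any dimension, with no assumption of local
compactness.

The usual fibering argument requires control of the \emph{coarse}
stabilizers, the sets of elements moving a point by a bounded amount.
On a locally finite complex these are finite unions of cosets of true
stabilizers, and on a tree they can be analyzed using normal forms. In
general neither method applies, and a coarse stabilizer may contain a
Gromov monster although every true stabilizer is free
(Example~\ref{ex:bad}). We shall see that non-positive curvature rules
this out.

We first state the results and compare them with earlier work, then
record their consequences for manifolds, and finally describe the plan
of the paper.

\subsection*{Groups acting on CAT(0) spaces}

Call an isometric action of a countable group $G$ on a complete CAT(0)
space $X$ \emph{admissible} if one of the following holds:
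\begin{enumerate}
\item[(i)] $X$ is a piecewise Euclidean or piecewise hyperbolic
  polyhedral complex with finitely many isometry types of cells
  (\emph{shapes}), and $G$ permutes the cells;
\item[(ii)] the orbits of $G$ are discrete and $X/G$ is compact.
\end{enumerate}
The action need not be proper, and in case (i) it need not be
cocompact. The basic example is the action of the fundamental group of
a non-positively curved complex of groups on its development.

\begin{permanence}
Let $G$ act admissibly on $X$.
\begin{enumerate}
\item If every point stabilizer is exact, then $G$ is exact. If every
  point stabilizer embeds coarsely in Hilbert space, then so does $G$.
\item If $X$ and every point stabilizer have FDC, then $G$ has FDC.
  The same holds for weak FDC.
\item $\asdim G\leq \asdim X+\sup_{x\in X}\asdim G_x$.
\end{enumerate}
\end{permanence}

Part (1) asks nothing further of $X$. Parts (2) and (3) do, and we
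have not been able to verify their hypothesis on $X$ in full
generality. It holds for finite dimensional CAT(0) cube complexes by a
theorem of Wright \cite{Wr}, and for buildings by a theorem of Dymara
and Schick \cite{DS}. We add a third class.

\begin{thmm}
A Gromov hyperbolic CAT(0) space which carries an admissible action
has finite asymptotic dimension.
\end{thmm}

This applies to every CAT($-1$) complex with finitely many shapes,
however large its links. Thus FDC and finite asymptotic dimension pass
from the local groups to the fundamental group of any negatively
curved finite complex of groups. Using buildings, we extend the
theorem of \cite{GTY} on linear groups as follows.

\begin{thmm}
Every countable subgroup of a split Kac--Moody group, over any field,
has FDC.
\end{thmm}

For trees, the Permanence Theorem is contained in
\cite{BD2,DG1,GTY}. For cube complexes the exactness statement is due
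to Guentner and Niblo \cite{GN}, and a version of (3) is due to Hagen
\cite{Hag}. Horbez and Huang \cite{HH} prove exactness for groups
acting on CAT($-1$) complexes. The proofs in \cite{GN,HH} go through
amenable actions on compactifications, and do not give FDC or treat
stabilizers which are merely embeddable. For proper cocompact actions,
exactness was a well known problem (see \cite{BCGO}), and was settled
very recently in \cite{Lin}; part (1) removes the properness from that
theorem. Finally, as we understand its statement, \cite{Be} asserts an
analogue of (3) for finite developable complexes of groups with no
curvature hypothesis. Example~\ref{ex:bad} shows that some hypothesis
is needed.

\subsection*{Topological rigidity}

The rigidity theorems of \cite{GTY} apply to every closed aspherical
manifold whose fundamental group has FDC. The Novikov conjecture holds
for every coarsely embeddable group \cite{Y,STY}. We therefore obtain
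the following.

\begin{corr}
Let $G$ act admissibly on $X$.
\begin{enumerate}
\item If the point stabilizers embed coarsely in Hilbert space, then
  $G$ satisfies the Novikov conjecture.
\item Suppose that the point stabilizers have FDC, and that $X$ is
  Gromov hyperbolic, a finite dimensional cube complex, or a building.
  Then every closed aspherical manifold with fundamental group $G$ is
  stably rigid. In dimension at least five its universal cover is
  boundedly rigid.
\end{enumerate}
\end{corr}

\subsection*{Organization and remarks}

Section~\ref{sec:prelim} collects the permanence results we use and
extracts from admissibility the one feature that we need.
Section~\ref{sec:stab} contains the main point, the theorem on coarse
stabilizers. Sections~\ref{sec:exact} and \ref{sec:hyp} concern the
space $X$: we show that it is always exact, and that it has finite
asymptotic dimension when it is hyperbolic. Examples are given in
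Section~\ref{sec:examples}, and the limits of the results are
discussed in Section~\ref{sec:conclusion}.

\section{Preliminaries}
\label{sec:prelim}

Every countable group carries a proper left-invariant metric, which we
write as $d(g,h)=|g^{-1}h|$. A collection of subsets of a metric space
is \emph{$r$-disjoint} if distinct members are at distance at least
$r$.

\subsection{Permanence for spaces}

A family of metric spaces is \emph{bounded} if the diameters of its
members have a common bound. A family $\mathcal X$ is
\emph{$r$-decomposable} over a family $\mathcal Y$ if each member of
$\mathcal X$ is the union of two subsets, each an $r$-disjoint union
of members of $\mathcal Y$. The families with FDC form the smallest
collection that contains the bounded families, and that contains
$\mathcal X$ whenever $\mathcal X$ is, for each $r$, $r$-decomposable
over one of its members. For weak FDC, `two' is replaced by a number
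depending on $\mathcal X$ but not on $r$.

A space has $\asdim\leq m$ if, for each $r$, it is covered by $m+1$
bounded $r$-disjoint families. It is \emph{exact} if, for all $R$ and
$\eta>0$, it has a partition of unity $\{\psi_i\}$ with uniformly
bounded supports such that $\sum_i|\psi_i(x)-\psi_i(y)|\leq\eta$
whenever $d(x,y)\leq R$. For countable groups this is Property A.

Throughout, $\PP$ denotes any one of the following properties: FDC,
weak FDC, $\asdim\leq m$, exactness, coarse embeddability in Hilbert
space. For families the last three are understood uniformly. Each of
them is a coarse invariant with the following features.

\begin{enumerate}
\item[(P1)] A family of spaces, each isometric to a subspace of one
  space with $\PP$, has $\PP$.
\item[(P2)] A finite union of subspaces with $\PP$ has $\PP$.
\item[(P3)] Let $Y=\bigcup Y_i$, where the family $\{Y_i\}$ has $\PP$.
  Suppose that for every $r$ there is a subspace $Y(r)\subset Y$ with
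  $\PP$ such that the sets $Y_i\setminus Y(r)$ are $r$-disjoint. Then
  $Y$ has $\PP$.
\item[(P4)] Let $f:Z\to X$ be a map for which $d(f(z),f(z'))$ is
  bounded in terms of $d(z,z')$. Suppose that the inverse image of
  every bounded family of subsets of $X$ has $\PP$.
  \begin{itemize}
  \item If $\PP$ is FDC or weak FDC and $X$ has $\PP$, then $Z$ has
    $\PP$.
  \item If $\PP$ is exactness or embeddability and $X$ is exact, then
    $Z$ has $\PP$.
  \item If $\PP$ is $\asdim\leq m$, then $\asdim Z\leq\asdim X+m$.
  \end{itemize}
\end{enumerate}
See \cite[\S3.1]{GTY} for FDC and weak FDC, \cite[\S\S3--4]{DG2} for
exactness and embeddability, and \cite{BD1,BDLM} for asymptotic
dimension.

\subsection{Colored covers}

Our reference for CAT(0) spaces is \cite{BH}. We use two standard
facts. The distance between two linearly parametrized geodesics is a
convex function. And if $\gamma:[0,1]\to X$ is such a geodesic and
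$o\in X$, then
\begin{equation}
\label{eq:cn}
 d(o,\gamma_s)^2\leq (1-s)\,d(o,\gamma_0)^2+s\,d(o,\gamma_1)^2
   -s(1-s)\,d(\gamma_0,\gamma_1)^2 .
\end{equation}

\begin{defn}
A \emph{colored cover} of $X$ is a bounded family
$\U=\U_0\cup\dots\cup\U_n$ of nonempty sets covering $X$, such that
for some $\e>0$ each $\U_j$ is $\e$-disjoint.
\end{defn}

Only one value of $\e$ is required, and it may be very small.

\begin{lem}
\label{lem:cover}
Let $G$ act admissibly on $X$. Then $X$ has a colored cover in which
each $\U_j$ is $G$-invariant, and the stabilizer of each member is the
stabilizer of a point.
\end{lem}

\begin{proof}
In case (i), let $n=\dim X$ and pass to the barycentric subdivision.
It has a vertex $b_\sigma$ for each cell $\sigma$; let
$\lambda_\sigma:X\to[0,1]$ be the corresponding barycentric
coordinate. There are finitely many shapes and $X$ is a length space,
so the $\lambda_\sigma$ have a common Lipschitz constant $L$. The sets
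\[
 U_\sigma=\{\,x:\lambda_\sigma(x)\geq 1/(n+1)\,\}
\]
form a bounded family covering $X$. If $\sigma\neq\tau$ have the same
dimension then $\lambda_\sigma$ vanishes on $U_\tau$, so that
$d(U_\sigma,U_\tau)\geq 1/(L(n+1))$. Let $\U_j$ consist of the
$U_\sigma$ with $\dim\sigma=j$. The stabilizer of $U_\sigma$ is that
of $b_\sigma$.

In case (ii), choose for each $x$ an $\e_x>0$ such that
$d(x,gx)\geq3\e_x$ whenever $gx\neq x$. The distinct translates of the
open ball $B(x,\e_x)$ are $\e_x$-disjoint, and the stabilizer of this
ball is $G_x$. Since $X/G$ is compact, finitely many of these orbits
of balls cover $X$. Use one color for each.
\end{proof}

\section{Coarse stabilizers}
\label{sec:stab}

For an isometric action of $G$ on $X$, a point $x$ and $\e>0$, let
$G_x^\e$ be the subgroup \emph{generated} by those $g$ for which
$d(x,gx)<\e$.

\begin{thm}
\label{thm:stab}
Let a countable group $G$ act isometrically on a CAT(0) space $X$.
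Suppose there is an $\e>0$ such that $G_x^\e$ has $\PP$ for every
$x\in X$. Then for every $o\in X$ and $t\geq 0$ the coarse stabilizer
$\{\,g\in G: d(o,go)\leq t\,\}$ has $\PP$.
\end{thm}

No uniformity in $x$ is assumed, apart from the value of $\e$. The
proof is modeled on the induction used for trees by Bell and
Dranishnikov \cite{BD1}, with squared distance in place of the length
of a normal form. What makes it work is that we treat all orbits at
once: the inductive step for one orbit calls on finitely many others,
namely orbits of midpoints.

\begin{proof}
Fix $o$. For $x\in X$ and an integer $k\geq0$ put
\[
 W_k(x)=\{\,g\in G: d(o,gx)^2<k\e^2/4\,\}.
\]
We show by induction on $k$ that $W_k(x)$ has $\PP$ for \emph{every}
$x\in X$. Taking $x=o$ and $k$ large then gives the theorem. The sets
$W_0(x)$ are empty.

Assume the assertion for $k$. Fix $x$, and write $Y=W_{k+1}(x)$ and
$H=G_x^\e$. Let the $Y_i$ be the intersections of $Y$ with the left
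cosets of $H$. Each is isometric to a subspace of $H$, so the family
$\{Y_i\}$ has $\PP$ by (P1).

Let $r>0$. For $s\in G$ let $m_s$ be the midpoint of $[x,sx]$, and put
\[
 Y(r)=Y\cap\bigcup_{|s|<r}W_k(m_s).
\]
The union is finite because the metric on $G$ is proper. By the
induction hypothesis, (P1) and (P2), the space $Y(r)$ has $\PP$.

We claim that the sets $Y_i\setminus Y(r)$ are $r$-disjoint. Let $g$
and $gs$ be elements of $Y$ lying in different cosets of $H$, with
$|s|<r$. Then $s\notin H$, and so $d(gx,gsx)=d(x,sx)\geq\e$. The
midpoint of $[gx,gsx]$ is $gm_s$. Hence \eqref{eq:cn} gives
\[
 d(o,gm_s)^2\leq\tfrac12d(o,gx)^2+\tfrac12d(o,gsx)^2-\tfrac14\e^2
   <\tfrac14k\e^2 .
\]
Thus $g\in W_k(m_s)$, so that $g\in Y(r)$. This proves the claim, and
$Y$ has $\PP$ by (P3).
\end{proof}

\begin{cor}
\label{cor:fibers}
Let $G$ act admissibly on $X$, and suppose that every point stabilizer
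has $\PP$. Then the orbit map $g\mapsto go$ satisfies the hypotheses
on $f$ in \textup{(P4)}.
\end{cor}

\begin{proof}
Take a cover as in Lemma~\ref{lem:cover}, with constant $\e$. Given
$x$, choose a member $U$ containing it. If $d(x,gx)<\e$ then $U$ and
$gU$ have the same color and are at distance less than $\e$, so
$gU=U$. Thus $G_x^\e$ lies in a point stabilizer, and
Theorem~\ref{thm:stab} applies.

Since the metric on $G$ is proper, $d(go,ho)$ is bounded in terms of
$d(g,h)$. The inverse image of a set of diameter at most $t$ lies in a
left translate of $\{\,g:d(o,go)\leq t\,\}$. We conclude by (P1).
\end{proof}

Together with (P4), this proves parts (2) and (3) of the Permanence
Theorem.

\begin{remark}
The proof of Theorem~\ref{thm:stab} uses only (P1)--(P3) and the fact
that, on bounded sets, passing to the midpoint of two well separated
points decreases the squared distance to $o$ by a definite amount. It
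applies equally to actions on uniformly convex Banach spaces.
\end{remark}

\section{Exactness of the space}
\label{sec:exact}

In view of Lemma~\ref{lem:cover}, Corollary~\ref{cor:fibers} and (P4),
part (1) of the Permanence Theorem follows from the next result.

\begin{thm}
\label{thm:exact}
A CAT(0) space which has a colored cover is exact.
\end{thm}

The proper cocompact case is the theorem of \cite{Lin} mentioned in
the introduction, where it is also obtained by constructing partitions
of unity. We claim no priority for the method; what we need is a
version free of local compactness.

The idea is to shrink a ball of radius $j$ to balls of radius $j-1$ by
a partition of unity with Lipschitz constant of order $1/j$. Measured
in $\ell^2$, the costs of successive steps add in squares, and
$\sum 1/j^2$ converges.

\begin{proof}
Let $\U=\U_0\cup\dots\cup\U_n$ be a colored cover with constant $\e$.
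After rescaling the metric, we may assume that
$\operatorname{diam}U+\e/2\leq1$ for all $U\in\U$. Choose points
$p_U\in U$, and put
\[
 \lambda_U(z)=\max\{0,\,1-2d(z,U)/\e\}.
\]
At any point at most $n+1$ of these functions are nonzero, and at
least one equals $1$. So $z\mapsto(\lambda_U(z))_U$ is a Lipschitz map
to $\ell^2(\U)$ whose values have norm at least one. Dividing by the
norm, we obtain a $C$-Lipschitz map $\phi=(\phi_U)$ from $X$ to the
unit sphere of $\ell^2(\U)$, for some $C$. Its coordinates are
nonnegative, and $\phi_U(z)\neq0$ implies $d(z,p_U)\leq1$.

For $p\in X$ and $j\geq2$, let $h_{j,p}(x)$ be the point of $[p,x]$ at
distance $(2/j)\,d(p,x)$ from $p$. By convexity $h_{j,p}$ is
$(2/j)$-Lipschitz. Since $\phi$ takes unit values,
\begin{equation}
\label{eq:step}
 \sum_U\phi_U(h_{j,p}(x))\,\phi_U(h_{j,p}(y))\geq 1-a_j,
 \qquad a_j=\frac{2C^2d(x,y)^2}{j^2}.
\end{equation}
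Moreover, if $d(p,x)\leq j$ and $\phi_U(h_{j,p}(x))\neq0$, then
\begin{equation}
\label{eq:shrink}
 d(p_U,x)\leq 1+(1-2/j)\,d(p,x)\leq j-1.
\end{equation}

Fix $o\in X$ and integers $N>k\geq1$. To a sequence
$\mathbf U=(U_N,\dots,U_{k+1})$ in $\U$ associate the points $p_N=o$
and $p_{j-1}=p_{U_j}$, and define
\[
 \xi^N_x(\mathbf U)=\prod_{j=k+1}^N\phi_{U_j}(h_{j,p_j}(x)).
\]
The factor of index $j$ depends only on $U_j$ and $U_{j+1}$. Summing
first over $U_{k+1}$, then over $U_{k+2}$, and so on, we see that
$\xi^N_x$ is a unit vector. Summing in the same order and using
\eqref{eq:step}, we find
\[
 \langle\xi^N_x,\xi^N_y\rangle\geq\prod_{j>k}\max\{0,1-a_j\}
 \geq1-\sum_{j>k}a_j\geq 1-\frac{2C^2d(x,y)^2}{k}.
\]
Hence $\|\xi^N_x-\xi^N_y\|_2\leq2C\,d(x,y)/\sqrt k$, and by the
Cauchy--Schwarz inequality
\begin{equation}
\label{eq:var}
 \sum_{\mathbf U}\bigl|\xi^N_x(\mathbf U)^2-\xi^N_y(\mathbf U)^2\bigr|
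 \leq\frac{4C\,d(x,y)}{\sqrt k}
\end{equation}
for all $x,y\in X$, whatever the value of $N$. If $d(o,x)\leq N$ and
$\xi^N_x(\mathbf U)\neq0$, repeated use of \eqref{eq:shrink} gives
$d(p_k,x)\leq k$.

It remains to combine different values of $N$. For $i\geq0$ let
\[
 \chi_i(x)=\max\{0,\,1-|i-d(o,x)/k|\},\qquad
 \psi_{i,\mathbf U}(x)=\chi_i(x)\,\xi_x^{(i+2)k}(\mathbf U)^2 .
\]
The $\chi_i$ sum to one, and $\chi_i$ vanishes outside the ball of
radius $(i+1)k$ about $o$. So the $\psi_{i,\mathbf U}$ form a
partition of unity, each member of which is supported in a ball of
radius $k$. By \eqref{eq:var},
\[
 \sum_{i,\mathbf U}|\psi_{i,\mathbf U}(x)-\psi_{i,\mathbf U}(y)|
 \leq\Bigl(\frac2k+\frac{4C}{\sqrt k}\Bigr)d(x,y).
\]
As $k$ is arbitrary, $X$ is exact.
\end{proof}

\section{Hyperbolic CAT(0) spaces}
\label{sec:hyp}

By Lemma~\ref{lem:cover}, the following result contains the statement
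on hyperbolic spaces made in the introduction.

\begin{thm}
\label{thm:hyp}
Let $X$ be a complete CAT(0) space with a colored cover
$\U_0\cup\dots\cup\U_n$. If $X$ is Gromov hyperbolic, then
$\asdim X\leq2n+1$.
\end{thm}

The standard proof for hyperbolic spaces \cite{Roe} flows toward a
base point until nearby points are within the hyperbolicity constant
$\delta$ of each other, and then appeals to bounded geometry. We have
no information at scale $\delta$, so we must bring the points within
$\e$. We do this by averaging circumcenters.

Recall that a nonempty bounded set $Z\subset X$ has a unique
circumcenter $c$, the minimizer of $F=\sup_{z\in Z}d(z,\cdot)^2$. The
circumradius is $\rho=F(c)^{1/2}$ \cite[II.2.7]{BH}.

\begin{lem}
\label{lem:centers}
Let $Z\subset Z'$ be nonempty bounded sets, with circumcenters $c,c'$
and circumradii $\rho,\rho'$. Then $d(c,c')^2\leq\rho'^2-\rho^2$.
\end{lem}

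\begin{proof}
Let $\gamma$ be the geodesic from $c$ to $c'$. We have
$F(c')\leq\rho'^2$, so \eqref{eq:cn} gives
\[
 \rho^2\leq F(\gamma_s)\leq(1-s)\rho^2+s\rho'^2-s(1-s)\,d(c,c')^2 .
\]
Subtract $\rho^2$, divide by $s$, and let $s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Fix $o\in X$, and let $\e$ be the constant of the cover. By
hyperbolicity there is a $\delta$ with the following property. If
\[
 0\leq t\leq(y|y')=\tfrac12\bigl(d(o,y)+d(o,y')-d(y,y')\bigr),
\]
then the points of $[o,y]$ and $[o,y']$ at distance $t$ from $o$ are
within $\delta$ of each other. Choose a power of two $M$ with
$2\delta\sqrt{2/M}<\e$.

Let $R>0$, and consider an annulus
$A_i=\{\,x:iR\leq d(o,x)<(i+1)R\,\}$. For $x\in A_i$, let $\pi(x)$ be
the point of $[o,x]$ at distance $\max\{0,(i-M-1)R\}$ from $o$. For
$0\leq j\leq M+1$ put
\[
 Z_j(x)=\{\,\pi(y): y\in A_i,\ d(x,y)\leq jR\,\}.
\]
Any two of the points $y$ appearing here have Gromov product at least
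$(i-M-1)R$, so $Z_j(x)$ has diameter at most $\delta$. Let $c_j(x)$ be
its circumcenter and $\rho_j(x)$ its circumradius. Then
$d(c_j(x),\pi(x))\leq\rho_j(x)\leq\delta$.

Let $x,y\in A_i$ with $d(x,y)\leq R$, and let $1\leq j\leq M$. Both
$Z_j(x)$ and $Z_j(y)$ contain $Z_{j-1}(x)$ and are contained in
$Z_{j+1}(x)$. Comparing each circumcenter with $c_{j-1}(x)$ by
Lemma~\ref{lem:centers}, we get
\[
 d(c_j(x),c_j(y))\leq2\bigl(\rho_{j+1}(x)^2-\rho_{j-1}(x)^2\bigr)^{1/2}.
\]
The sum over $j$ of the expressions in parentheses is at most
$2\delta^2$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:avg}
 \frac1M\sum_{j=1}^Md(c_j(x),c_j(y))\leq2\delta\sqrt{2/M}<\e .
\end{equation}

Define $\Phi_i(x)$ from the list $c_1(x),\dots,c_M(x)$ by replacing
consecutive pairs with their midpoints, repeatedly, until one point
remains. By convexity $d(\Phi_i(x),\Phi_i(y))$ is at most the left
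side of \eqref{eq:avg}, and $d(\Phi_i(x),\pi(x))\leq\delta$. Thus
$\Phi_i:A_i\to X$ moves points by at most $(M+2)R+\delta$, and sends
points at distance at most $R$ to points at distance less than $\e$.

The sets $\Phi_i^{-1}(U)$, for $i\geq0$ and $U\in\U$, therefore form a
bounded family covering $X$. Those for which the parity of $i$ and the
color of $U$ are fixed are $R$-disjoint. There are $2(n+1)$ such
subfamilies.
\end{proof}

\section{Further examples}
\label{sec:examples}

We begin with complexes of groups, for which we refer to
\cite[III.$\mathcal C$]{BH}.

\begin{cor}
Let $G$ be the fundamental group of a non-positively curved complex of
countable groups over a finite connected polyhedral complex. If the
local groups are exact, or coarsely embeddable, then so is $G$. If the
universal development is Gromov hyperbolic, then $G$ also inherits FDC
and finite asymptotic dimension from the local groups.
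\end{cor}

\begin{proof}
Such a complex of groups is developable, and its universal development
is a CAT(0) complex with finitely many shapes
\cite[III.$\mathcal C$.4.17]{BH}. The point stabilizers are the
conjugates of the local groups. Apply the Permanence Theorem and
Theorem~\ref{thm:hyp}.
\end{proof}

Next we treat Kac--Moody groups, by which we mean the values of Tits'
functors on fields \cite{Re}.

\begin{cor}
A countable subgroup $G$ of a split Kac--Moody group has FDC.
\end{cor}

\begin{proof}
The Kac--Moody group acts on a pair of buildings. Their Davis
realizations $X_+$ and $X_-$ are piecewise Euclidean CAT(0) complexes
with finitely many shapes \cite{Da}, and have finite asymptotic
dimension \cite{DS}. So $G$ acts admissibly on $X_+\times X_-$, and
this space has FDC \cite[\S4]{GTY}.

A point stabilizer lies in the intersection of two parabolic subgroups
of finite type and opposite signs. Such an intersection acts on a
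finite dimensional subspace of the adjoint representation, with
abelian kernel \cite[Chapter 10]{Re}. Countable linear groups and
abelian groups have FDC, and FDC is stable under extensions
\cite{GTY}. So the point stabilizers have FDC, and the Permanence
Theorem applies.
\end{proof}

Our last example is an admissible action which is neither proper nor
polyhedral.

\begin{example}
The mapping class group of a closed surface of genus at least two acts
on the Weil--Petersson completion of Teichm\"uller space. This is a
complete CAT(0) space which is not locally compact. The orbits are
discrete, the quotient is compact, and the point stabilizers are
virtually abelian; see \cite{Wo}. Part (1) of the Permanence Theorem
thus gives a short proof of the theorem of Kida \cite{Ki} and
Hamenst\"adt \cite{Ham} that mapping class groups are exact.
\end{example}

\section{Concluding remarks}
\label{sec:conclusion}

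\subsection{The role of curvature}

Simple connectivity cannot replace the CAT(0) condition in any part of
the Permanence Theorem, even for cocompact actions with finitely
generated stabilizers.

\begin{example}
\label{ex:bad}
Let $Q$ be a finitely presented group which does not embed coarsely in
Hilbert space \cite{Gr,AD}. Let $\phi:F\to Q$ be a surjection from a
finitely generated free group. The group $G=Q\times F$ is finitely
presented and has none of the properties $\PP$. It contains the free
subgroups
\[
 H_1=\{1\}\times F,\qquad H_2=\{\,(\phi(w),w):w\in F\,\}.
\]
Moreover $G=H_2H_1$, since
$(\phi(u),w)=(\phi(u),u)\,(1,u^{-1}w)$.

Take the Cayley $2$-complex of a finite presentation of $G$ whose
generators include bases of $H_1$ and $H_2$. For each coset $gH_i$,
attach a cone on the tree formed by that coset and the edges labeled
by the basis of $H_i$. The resulting $2$-complex is simply connected,
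and $G$ acts on it cocompactly, with cell stabilizers that are trivial
or free of finite rank. Since $G=H_2H_1$ the complex is bounded, so it
has asymptotic dimension zero, and all of $G$ is a coarse stabilizer.
\end{example}

\subsection{The hypothesis on the space}

Theorem~\ref{thm:stab} settles the part of the permanence problem
which concerns the group. For FDC, what remains is a question about
the space alone.

\begin{que}
Does a CAT(0) polyhedral complex with finitely many shapes have FDC,
or even finite asymptotic dimension, when it is not locally finite?
\end{que}

A positive answer would make FDC stable under all non-positively
curved finite complexes of groups. The partitions of unity in
Theorem~\ref{thm:exact} do not decide the matter, since we have no
bound on their multiplicity.

\begin{thebibliography}{BDLM}
\footnotesize

\bibitem[AD]{AD} G. Arzhantseva and T. Delzant, \emph{Examples of
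random groups}, preprint, 2008.

\bibitem[Be]{Be} G. Bell, \emph{Asymptotic properties of groups acting
on complexes}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[BD1]{BD1} G. Bell and A. Dranishnikov, \emph{On asymptotic
dimension of groups}, Algebr. Geom. Topol. 1 (2001).

\bibitem[BD2]{BD2} G. Bell and A. Dranishnikov, \emph{A Hurewicz-type
theorem for asymptotic dimension and applications to geometric group
theory}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem[BCGO]{BCGO} M. Blufstein, V. Chepoi, H. Gui and D. Osajda,
\emph{Fit systolic groups, exactly}, arXiv:2602.16472.

\bibitem[BH]{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[BDLM]{BDLM} N. Brodskiy, J. Dydak, M. Levin and A. Mitra,
\emph{A Hurewicz theorem for the Assouad--Nagata dimension}, J. Lond.
Math. Soc. 77 (2008).

\bibitem[DG1]{DG1} M. Dadarlat and E. Guentner, \emph{Constructions
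preserving Hilbert space uniform embeddability of discrete groups},
Trans. Amer. Math. Soc. 355 (2003).

\bibitem[DG2]{DG2} M. Dadarlat and E. Guentner, \emph{Uniform
embeddability of relatively hyperbolic groups}, J. Reine Angew. Math.
612 (2007).

\bibitem[Da]{Da} M. Davis, \emph{Buildings are CAT(0)}, in Geometry
and cohomology in group theory (Durham, 1994), London Math. Soc.
Lecture Note Ser. 252, 1998.

\bibitem[DS]{DS} J. Dymara and T. Schick, \emph{Buildings have finite
asymptotic dimension}, Russ. J. Math. Phys. 16 (2009).

\bibitem[Gr]{Gr} M. Gromov, \emph{Random walk in random groups}, Geom.
Funct. Anal. 13 (2003).

\bibitem[GN]{GN} E. Guentner and G. Niblo, \emph{Complexes and
exactness of certain Artin groups}, Algebr. Geom. Topol. 11 (2011).

\bibitem[GTY]{GTY} E. Guentner, R. Tessera and G. Yu, \emph{A notion
of geometric complexity and its application to topological rigidity},
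arXiv:1008.0884. Section numbers refer to the arXiv version.

\bibitem[Hag]{Hag} M. Hagen, \emph{Weak hyperbolicity of cube
complexes and quasi-arboreal groups}, J. Topol. 7 (2014).

\bibitem[Ham]{Ham} U. Hamenst\"adt, \emph{Geometry of the mapping
class groups I: boundary amenability}, Invent. Math. 175 (2009).

\bibitem[HH]{HH} C. Horbez and J. Huang, \emph{Boundary amenability
and measure equivalence rigidity among two-dimensional Artin groups of
hyperbolic type}, arXiv preprint.

\bibitem[Ki]{Ki} Y. Kida, \emph{The mapping class group from the
viewpoint of measure equivalence theory}, Mem. Amer. Math. Soc. 196
(2008).

\bibitem[Lin]{Lin} \emph{Linear isoperimetric inequalities in
cocompact Hadamard spaces}, arXiv:2612.22848.

\bibitem[Re]{Re} B. R\'emy, \emph{Groupes de Kac--Moody d\'eploy\'es
et presque d\'eploy\'es}, Ast\'erisque 277 (2002).

\bibitem[Roe]{Roe} J. Roe, \emph{Hyperbolic groups have finite
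asymptotic dimension}, Proc. Amer. Math. Soc. 133 (2005).

\bibitem[STY]{STY} G. Skandalis, J.-L. Tu and G. Yu, \emph{The coarse
Baum--Connes conjecture and groupoids}, Topology 41 (2002).

\bibitem[Wo]{Wo} S. Wolpert, \emph{Geometry of the Weil--Petersson
completion of Teichm\"uller space}, Surveys in Differential Geometry
VIII (2003).

\bibitem[Wr]{Wr} N. Wright, \emph{Finite asymptotic dimension for
CAT(0) cube complexes}, Geom. Topol. 16 (2012).

\bibitem[Y]{Y} G. Yu, \emph{The coarse Baum--Connes conjecture for
spaces which admit a uniform embedding into Hilbert space}, Invent.
Math. 139 (2000).

\end{thebibliography}

\end{document}
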